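\documentclass{article}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{propo}[lem]{Proposition}
\newtheorem{rema}[lem]{Remark}
\newtheorem{defi}[lem]{Definition}
\newenvironment{proof}{\paragraph*{Proof}}{\hfill$\Box$\par\medskip}

\newcommand\F{{\mathbb F}}
\newcommand\PP{{\mathbb P}}
\newcommand\n{{\mathfrak n}}
\newcommand\g{{\mathfrak g}}
\newcommand\s{{\mathfrak s}}
\newcommand\h{{\mathrm h}}
\newcommand\TT{{\mathcal T}}
\newcommand\NN{{\mathcal N}}
\newcommand\WW{{\mathcal W}}
\newcommand\Res{\mathop{\mathrm{Res}}\nolimits}

\title{Points of small degree on Drinfeld modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a method for bounding the height of algebraic points on Drinfeld modular curves, and use it to
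determine their points of small degree when the characteristic $p$ is large.

Let $\n\in\F_q[T]$ be squarefree, of degree at least $n\geq4$, and let $p$ be large in terms of $n$. We prove
that the points of $Y_0(\n)$ of degree at most $q^{n-3}/C_n$ over $\F_q(T)$ have $j$-height $O_n(q^2)$; the
exponent $n-3$ is optimal. Those of degree at most $q/C_4$ are CM points. This settles, in large
characteristic and for all squarefree levels, the function field analogues of the quadratic isogeny problem
and of the problem of rational points on $X_0^+$. If $q=p$, all points of degree at most $p^{n-4}/C_n$ are
CM points.

\medskip
AMS Mathematics Subject Classification 11G09 (primary), 11G18, 11G50, 14G05 (secondary).
\end{abstract}

\tableofcontents

\section{Introduction}

Let $q$ be a power of a prime $p$, put $A=\F_q[T]$ and $K=\F_q(T)$, and let $\n\in A$ be a squarefree
polynomial of degree $n$. The curve $Y_0(\n)$ classifies Drinfeld $A$-modules of rank two with a cyclic
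$\n$-isogeny; we write $X_0(\n)$ for its compactification. Points of small degree over $K$ have two obvious
sources. The first consists of the cusps and the points with complex multiplication (CM). The second
consists of the fibers of functions of small degree. For instance $X_0(\n)$ is hyperelliptic when $n=3$
(\cite{Sc97}). So whenever $\n$ has a divisor of degree $3$, there are non-CM points of degree at most
$2(q+1)^{n-3}$ and of arbitrarily large height. As for classical modular curves, one expects that well below
this threshold only the first source remains. Already for quadratic points this contains the question of
rational points on the Atkin-Lehner quotient $X_0^+(\n)$, where rank zero quotients of the jacobian are not
expected to exist.

Our approach is to compare two heights. To a point of $Y_0(\n)$ of degree $d$ we attach a configuration $u$ of
$n$ points on a line, and one extra point $c$. The $q$-th power of $u$ is a simple function of $u$, $c$
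and~$T$, so the height of $c$ is at least about $q$ times that of $u$, up to a bounded term. On the other
hand, $c$ shows up in the derivative of $u$. If $d$ is small, the coordinates of $u$ satisfy polynomial relations
of degree about $d^{1/(n-3)}$, and by differentiating them one gets equations for $c$. Provided these are
not trivial, the height of $c$ is at most about $d^{1/(n-3)}$ times that of $u$, again up to a bounded term.
When $d^{1/(n-3)}$ is small compared to $q$, the two inequalities bound both heights. Most of the work lies
in proving that the equations are not trivial, and then in showing that the remaining points of small height
have complex multiplication.

Let $\h$ be the Weil height on $\overline K$, normalized by $\h(T)=1$. Our main result is as follows (see
Theorems~\ref{theoheight} and~\ref{theodegree}).

\begin{theo}\label{main}
For each integer $n\geq4$ there is a constant $C_n$ with the following property. Assume $p>C_n$. Let $\n\in A$
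be squarefree, of degree at least $n$. Let $\phi$ be a Drinfeld $A$-module of rank two over an extension $L$
of $K$ of degree $d$, having an $L$-rational cyclic $\n$-isogeny.
\begin{itemize}
\item[(a)] If $d\leq q^{n-3}/C_n$, then $\h(j(\phi))\leq C_nq^2$.
\item[(b)] If $n=4$ and $d\leq q/C_4$, then $\phi$ has complex multiplication.
\item[(c)] If $q=p$ and $d\leq p^{n-4}/C_n$, then $\phi$ has complex multiplication.
\end{itemize}
\end{theo}

The extension $L/K$ need not be separable, and (b) is uniform over all squarefree levels of degree at least $4$.
In large characteristic, the quadratic points of all these curves are therefore cusps or CM points
(Corollary~\ref{quadratic}). The examples above show that degree $4$ cannot be replaced by $3$, and that the
ranges of $d$ in (a) and (b) are optimal up to the constants. Part (c) is an isogeny estimate which involves
no height and is linear in $d$. Its exponent falls short by one of the expected $n-3$. We have not made the
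$C_n$ explicit, and we prove nothing in small characteristic.

For elliptic curves, the rational points of $X_0(N)$ were determined in prime level by Mazur~\cite{Ma78}.
Torsion in bounded degree was bounded by Merel~\cite{Me96} (see~\cite{Ya26} for a recent new proof), and the
question of Atkin-Lehner quotients was raised by Elkies~\cite{El04}. For Drinfeld modules, uniformity questions
go back to Poonen~\cite{Po97} and Schweizer~\cite{Sc03}. P\'al~\cite{Pa10} proved that $Y_0(\n)(K)$ is empty if
$q=2$ and $\n$ is a prime of degree at least $3$, and Ishii~\cite{Is22} treated the $K$-points for primes of
degree $4$. Armana~\cite{Ar12} adapted Merel's method to torsion points over extensions of small degree,
under a hypothesis on Drinfeld modular forms. The isogeny theorem of David and Denis~\cite{DD99} holds in every
degree, but its bound depends on the height of the module.

Several ideas used here are borrowed. Playing derivations against Frobenius is classical in diophantine
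geometry over function fields (see for instance~\cite{Sa66}), and auxiliary polynomials of degree less than $p$
are used in the spirit of Stepanov~\cite{St69}. Our configurations are a coordinate form of Anderson's
motive~\cite{An86} with its level structure. The description of covectors as Higgs fields is that of
Hitchin~\cite{Hi87}, and the link between their discriminants and elementary transformations is familiar from the
theory of Hecke curves~\cite{HR04}. We keep track of error terms with ultraproducts of Frobenius maps, a setting
studied by Hrushovski~\cite{Hr04}. What we need from these theories is elementary and is proved below.

\medskip

Section~\ref{configurations} attaches a configuration to an isogeny, proves the first height inequality, and
gives a criterion for complex multiplication. Section~\ref{higgs} describes first order variations of
configurations. Section~\ref{auxiliary} constructs the auxiliary polynomials. The reverse height inequality is
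proved in Section~\ref{comparison}, and yields (a) and (b). Section~\ref{degree} proves (c).

\bigskip
\noindent{\bf Convention.} Throughout, $p$ is odd, and $\n$ is squarefree of degree at least $4$. We denote by
$\Omega$ an algebraic closure of $K$, by $k$ the algebraic closure of $\F_q$ in $\Omega$, and by
$\Theta\subset k$ the set of roots of $\n$. A Drinfeld module is CM if its endomorphism ring over $\Omega$
is larger than $A$.

\section{Drinfeld modules, isogenies and configurations}\label{configurations}

\subsection{Heights}

For $x\in\Omega\setminus k$ one has $\h(x)=[k(T,x):k(x)]/[k(T,x):k(T)]$, and we set $\h=0$ on $\PP^1(k)$. Thus
$\h(x^q)=q\,\h(x)$ and $\h(1/x)=\h(x)$. A nonconstant element of degree at most $d$ over $k(T)$ has height at
least $1/d$. If $G$ is a polynomial over $k$, of degree at most $D_i$ in the $i$-th variable, then
$$
\h(G(x_1,\dots,x_m))\leq\sum_iD_i\,\h(x_i).
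$$
The height of a root of a nonzero polynomial is at most the sum of the heights of its coefficients.

\subsection{The configuration of an isogeny}

Write $\phi_T=T+g\tau+\Delta\tau^2$, where $\tau$ is the $q$-th power map, so that $j=g^{q+1}/\Delta$.
Let $W\simeq A/\n$ be the kernel of the isogeny; it is stable under the absolute Galois group of $L$. If $j=0$ then
$\phi$ is CM and Theorem~\ref{main} is clear, so we always assume $g\neq0$. The automorphism group of $\phi$ is then
$\F_q^*$, which preserves $W$. We may therefore replace $\phi$ by a twist defined over $K(j)$, and $L$ by the separable
closure of $K(j)$ in $L$.

Put $F=kL$, a function field in one variable over $k$, with $[F:k(T)]\leq d$. Fix a nonzero $k$-derivation $\partial$
of $F$. Its field of constants is $F_0=F^p$. As $F/k(T,j)$ is separable, $\partial T$ and $\partial j$ are not both zero.

\begin{lem}\label{points}
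There are points $r_\theta\in\PP^1(F)$, for $\theta\in\Theta$, such that
\begin{equation}\label{riccati}
\frac{\theta^q-T}{r_{\theta^q}}=g+\Delta r_\theta^q .
\end{equation}
They take at least two finite values. If they are all finite, the four vectors $(1)$, $(\theta)$, $(r_\theta)$,
$(\theta r_\theta)$ of $\Omega^\Theta$ are linearly independent.
\end{lem}

\begin{proof}
The space $W\otimes_{\F_q}k$ has a basis $(\epsilon_\theta)$ of eigenvectors for $\phi_T$, with eigenvalues $\theta$.
We choose it so that the $q$-Frobenius of $k$ maps $\epsilon_\theta$ to $\epsilon_{\theta^q}$. Extend
$\tau^i\colon W\to\Omega$ by $k$-linearity, and let $x_{i,\theta}$ be the image of $\epsilon_\theta$. Then
$$
x_{i+1,\theta^q}=x_{i,\theta}^q,\qquad(\theta-T)x_{0,\theta}=gx_{1,\theta}+\Delta x_{2,\theta}.
$$
If $x_{0,\theta}=x_{1,\theta}=0$, these relations give the same vanishing at $\theta^{1/q}$, hence at all conjugates of
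$\theta$. This is impossible, since the corresponding eigenvectors span a space which contains nonzero elements
of $W$. So $r_\theta=x_{1,\theta}/x_{0,\theta}$ is well defined in $\PP^1$, and satisfies~(\ref{riccati}). It is
$F$-rational, because the Galois group of $F$ multiplies each $\epsilon_\theta$ by scalars.

If $r_\theta=\infty$, then $r_{\theta^q}=0$, and $r_{\theta^{q^2}}$ is finite and nonzero as $g\neq0$. If all the
$r_\theta$ are finite, (\ref{riccati}) shows that they are not all equal. Finally, a linear relation between our four
vectors gives a combination of $1$, $\phi_T$, $\tau$, $\tau\phi_T$ which kills $W$. These have distinct
$\tau$-degrees, at most $3$, whereas $\dim_{\F_q}W\geq4$. So the relation is trivial.
\end{proof}

Choose $\alpha,\beta\in\Theta$ with $r_\alpha$, $r_\beta$ finite and distinct. Twisting $\phi$ over $F$ multiplies all the
$r_\theta$ by an arbitrary element of $F^*$, so we may assume $r_\beta-r_\alpha=1$. Set
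$$
c=-r_\alpha,\qquad u_\theta=r_\theta+c,\qquad v_{\theta^q}=u_\theta^q,\qquad b=c^q-g/\Delta,\qquad\mu=1/\Delta .
$$
Thus $u_\alpha=0$, $u_\beta=1$ and $\partial v=0$. Equation~(\ref{riccati}) says that the homography $z\mapsto w$ defined by
\begin{equation}\label{homography}
(z-c)(w-b)=\mu(t-T)
\end{equation}
maps $u_\theta$ to $v_\theta$ when $t=\theta$. Since $j=(c^q-b)^{q+1}/\mu^q$, we have
\begin{equation}\label{nonzero}
(\partial T,\partial b)\neq(0,0).
\end{equation}
The height of the configuration is by definition $a=\max_\theta\h(u_\theta)$.

\begin{lem}\label{easy}
One has $qa\leq4(1+a+\h(c))$ and $\h(j)\leq5q^2(1+a+\h(c))$. Moreover $b$ and $\mu$ are rational functions over $k$ of
$T$, $c$, $u_{\alpha^q}$ and $u_{\beta^q}$.
\end{lem}

\begin{proof}
Each $\rho_\theta=(\theta-T)/(u_\theta-c)$ has height at most $1+a+\h(c)$, and $v_\theta=b+\mu\rho_\theta$. From
$v_{\alpha^q}=0$ and $v_{\beta^q}=1$ we get $\mu=1/(\rho_{\beta^q}-\rho_{\alpha^q})$, $b=-\mu\rho_{\alpha^q}$ and
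$v_\theta=\mu(\rho_\theta-\rho_{\alpha^q})$. All assertions follow.
\end{proof}

\subsection{Frobenius and complex multiplication}

Let $t$ and $z$ be indeterminates, and define $w$ by~(\ref{homography}). Let $\g\simeq\mathfrak{sl}_2(\Omega(t))$ be
the Lie algebra of vector fields $U(t,z)\,d/dz$, where $U\in\Omega(t)[z]$ has degree at most $2$. We identify
such a field with the polynomial $U$, and call it {\em affine} if its degree in $z$ is at most~$1$. The invariant form
$$
\Big\langle\sum\kappa_iz^i,\sum\kappa'_iz^i\Big\rangle=\kappa_2\kappa'_0+\kappa_0\kappa'_2-\tfrac12\kappa_1\kappa'_1
$$
satisfies $\langle(z-x)^2,U\rangle=U(x)$, and $-2\langle U,U\rangle$ is the discriminant of $U$. It vanishes exactly when
$U$ is nilpotent. The bracket of two independent elements spans their orthogonal complement. In the coordinate
$w$, the field $\kappa_2(z-c)^2+\kappa_1(z-c)+\kappa_0$ reads
\begin{equation}\label{change}
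-\Big(\frac{\kappa_0}{\mu(t-T)}(w-b)^2+\kappa_1(w-b)+\kappa_2\mu(t-T)\Big)\frac d{dw}.
\end{equation}
Let $\sigma$ be the automorphism of $\Omega(t,z)$ which is the $q$-th power on $\Omega$, fixes $t$, and maps $z$ to $w$. It
acts semilinearly on $\g$, compatibly with the form.

\begin{lem}\label{CM}
If $\sigma$ preserves a line or a plane of $\g$, then $\phi$ is CM.
\end{lem}

\begin{proof}
Let $t$ act on $M=\Omega\{\tau\}$ through right multiplication by $\phi_T$. Then $M$ is free over $\Omega[t]$, with basis
$1,\tau$. Left multiplication by $\tau$ is semilinear, and its matrix is invertible away from $t=T$. View $z-c$ as the
ratio of the second basis vector to the first. Then $\g$ is the space of traceless endomorphisms of
$M\otimes\Omega(t)$, and $\sigma$ is conjugation by $\tau$.

By orthogonality we may assume $\sigma U=\lambda U$, with $U\neq0$ and $\lambda\in\Omega(t)$. No line of $M\otimes\Omega(t)$
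is stable under $\tau$, which changes the parity of $\tau$-degrees. So $U$ is not nilpotent. As
$\sigma\langle U,U\rangle=\lambda^2\langle U,U\rangle$, the set of points where $\langle U,U\rangle$ has odd order is
stable under Frobenius. After rescaling $U$ we thus have $\langle U,U\rangle\in\F_q[t]$ and $\lambda=\pm1$. Multiplying by a
$(q-1)$-th root of $\lambda$, we get $\sigma U=U$.

If $x^q\neq T$, the matrix of $U$ now has a pole at $x$ if and only if it has one at $x^q$. As the poles are finite in
number, they lie in $k$. A multiple of $U$ by a nonzero element of $\F_q[t]$ is therefore a non-scalar endomorphism of
$M$ commuting with $\tau$. It is right multiplication by an endomorphism of $\phi$ which is not in $A$.
\end{proof}

\section{Higgs fields and sections}\label{higgs}

\subsection{Vectors and covectors}

A {\em vector at $u$} is a family of tangent vectors to $\PP^1$ at the points $u_\theta$. If $\Xi\in\g$ is regular on
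$\Theta$, its values at the $(\theta,u_\theta)$ form such a vector, written $\Xi(u)$. We identify vectors at $u$ and at $v$
by means of~(\ref{homography}). When $u_\theta=\infty$, its {\em coordinate} will mean $1/u_\theta$, and similarly for $v$.

Consider a first order variation of $u,v,T,c,b,\mu$, denoted by dots, which preserves the relations~(\ref{homography})
between the $u_\theta$ and the $v_\theta$. Differentiating gives
\begin{equation}\label{variation}
\dot u-\dot v=\Xi(u),\qquad\Xi=\dot c+\frac{\dot\mu}\mu(z-c)+\frac{\xi}{t-T},\qquad
\xi=\frac{\dot b}\mu(z-c)^2-\dot T(z-c).
\end{equation}
By~(\ref{change}), $-\Xi$ is given in the coordinate $w$ by the same formula, with $(z,c)$ and $(w,b)$ exchanged. Its
residue at $T$ is then $\eta=\dot c\,(w-b)^2/\mu-\dot T(w-b)$.

\begin{defi}
A Higgs field for $u$ is a finite sum $U=\sum_\theta U_\theta/(t-\theta)$, where $U_\theta\in\Omega\cdot(z-u_\theta)^2$
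(or $U_\theta\in\Omega$ if $u_\theta=\infty$), such that $\sum U_\theta$ does not depend on $z$. Higgs fields for $v$ are
defined in the same way, in the coordinate $w$.
\end{defi}

Note that $\sigma$ maps the Higgs fields for $u$ bijectively onto those for $v$. The product of $U_\theta$ with a vector
field depends only on the value of the latter at $u_\theta$, so $U_\theta$ is a covector at $u_\theta$. Summing over
$\theta$ gives a pairing $U\cdot\dot u$. The Higgs fields are exactly the covectors which kill the affine vector
fields $1$ and $z$. Suppose $\Xi$ has only one finite pole $t_1\notin\Theta$, and has an affine value at $t=\infty$. Then
$\langle U,\Xi\rangle=O(t^{-2})$, so that
\begin{equation}\label{residue}
U\cdot\Xi(u)=-\Res_{t=t_1}\langle U,\Xi\rangle .
\end{equation}
For Higgs fields $U$ for $u$ and $U'$ for $v$, (\ref{variation}) thus gives
\begin{equation}\label{pairing}
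U\cdot(\dot v-\dot u)=\langle U(T),\xi\rangle,\qquad U'\cdot(\dot u-\dot v)=\langle U'(T),\eta\rangle ,
\end{equation}
where $U'(T)$ is computed in the coordinate $w$.

\begin{lem}\label{basic}
Let $U$ be a Higgs field for $u$.
\begin{itemize}
\item[(a)] If its discriminant has no simple pole (for instance, if it is a square), then $U$ is nilpotent.
\item[(b)] If $U(T)\in\Omega\cdot(z-c)^2$, then $U$ is also a Higgs field for $v$, and $U\cdot\dot u=U\cdot\dot v$ for every variation.
\end{itemize}
\end{lem}

\begin{proof}
The residues of $U$ are nilpotent, so its discriminant has at most simple poles. It also vanishes at infinity, whence (a).
In (b), with the notation of~(\ref{change}), we have $\kappa_0(T)=0$, $\kappa_0=O(t^{-1})$ and $\kappa_1,\kappa_2=O(t^{-2})$.
So~(\ref{change}) is regular at $T$ and has the required decay. Conclude with~(\ref{pairing}), as $\xi(c)=0$.
\end{proof}

\subsection{Sections}

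A {\em section} is a point $z=P/Q$ of $\PP^1(\Omega(t))$, with $P$ and $Q$ coprime polynomials. The {\em degree} of the
pair $(P,Q)$, and of the section, is $e=\max(2\deg P,2\deg Q+1)\geq0$. The section {\em meets} $\theta$ if its value at
$\theta$ is $u_\theta$. It has {\em excess at least $s$} if it meets at least $e+s$ elements of $\Theta$. The nilpotent lines
$\Omega(t)\cdot(Qz-P)^2$ of $\g$ correspond bijectively to the sections, so $\sigma$ permutes the sections.

\begin{lem}\label{sections}
Let $\ell=P/Q$ be a section of degree $e$.
\begin{itemize}
\item[(a)] The section $\sigma\ell$ meets $\theta^q$ if and only if $\ell$ meets $\theta$. Its degree is $e+1$ if its value
at $T$ is $c$, and $e-1$ otherwise.
\item[(b)] If $\ell$ has excess at least $0$, it is defined over the field generated over $k$ by the coordinates of $e$ of the $u_\theta$.
\item[(c)] Let $s\geq1$. The line of $\ell$ contains $s$ Higgs fields for $u$ independent over $\Omega$ if and only if $\ell$ has
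excess at least $s$. These Higgs fields kill $\partial u$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $\sigma\ell=P'/Q'$, with $Q'=\sigma P-b\,\sigma Q$ and $P'=cQ'+\mu(t-T)\sigma Q$. This pair has degree $e+1$. If
$Q'(T)\neq0$, it is coprime and has value $c$ at $T$. Otherwise its greatest common divisor is $t-T$, and the value at $T$ is
not $c$, as $(\sigma Q)(T)\neq0$. The first assertion is clear.

(b) Meeting $e$ given roots is a linear system on the pairs of degree at most $e$, defined over the field in question.
If $(P_1,Q_1)$ is any nonzero solution, $PQ_1-P_1Q$ has $e$ zeros and degree less than~$e$, so it vanishes.

(c) Let $\Pi$ be the product of the $t-\theta$ over the roots met by $\ell$. The Higgs fields in the line are the
$U=\nu\,(Qz-P)^2/\Pi$, for $\nu$ a polynomial of degree less than $\deg\Pi-e$. If $U\neq0$, we can take $P,Q\in F[t]$ by (b).
Then $U\cdot\partial u$ is the sum of the residues of $\nu\,(Q\,\partial P-P\,\partial Q)/\Pi$, which is $O(t^{-2})$.
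\end{proof}

\subsection{Constant configurations}

\begin{propo}\label{constant}
If $a=0$, then $\phi$ is CM.
\end{propo}

\begin{proof}
Suppose first that some $u_\theta$ is infinite. Then $c=u_{\theta^q}$ and $b=v_\theta$ lie in $k$. If $u_{\theta'}\neq c,\infty$, then
$\mu(\theta'-T)\in k$, so there is at most one such $\theta'$. By~(\ref{riccati}), Frobenius maps the set of roots where $u=\infty$ onto
the set where $u=c$, and the latter into the set where $u\neq c,\infty$. Hence $\deg\n\leq3$, which we have excluded.

So all the $u_\theta$ are finite. Apply~(\ref{variation}) to $\partial$, and put $U=(t-T)\Xi$, which is nonzero by~(\ref{nonzero}). It lies
in the span of $1,t,z,tz,z^2$, and $U(u)=0$. It has the same shape in the coordinate $w$, so $\sigma^{-1}U$ has these two
properties as well. By the last assertion of Lemma~\ref{points}, $U$ and $\sigma^{-1}U$ are proportional. Now apply Lemma~\ref{CM}.
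\end{proof}

\section{Auxiliary polynomials and derivations}\label{auxiliary}

\subsection{Relations of small degree}

Write $T=S^{p^i}$ with $i\geq0$, $S\in F$ and $\partial S\neq0$. Call a polynomial relation over $k$ between elements of $F$
{\em smooth} if its differential does not vanish at the point they define.

\begin{lem}\label{relations}
Let $x_1,\dots,x_m\in F$ have height at most $a$.
\begin{itemize}
\item[(a)] There is a smooth relation $G(x_1,\dots,x_m,S)=0$ with
$$a\deg_xG+\h(S)\deg_SG=O_m(1+d^{1/m}a).$$
\item[(b)] If $m\geq2$, there is a smooth relation $G(x_1,\dots,x_m)=0$ of degree $O_m(1+(da)^{1/(m-1)})$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the $D^mD'$ monomials of degree less than $D$ in each $x_i$, and less than $D'$ in $S$. Their values lie in the
Riemann-Roch space of an effective divisor of degree at most $d(mDa+(D'-1)\h(S))$. The dimension of that space is at most this
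degree plus one. For (a), take $D=\lceil(4d)^{1/m}\rceil$ and $D'=\lceil(1+mDa)/\h(S)\rceil$; the dimension is then at most $2dD'$.
For (b), take $D'=1$ and $D$ minimal with $D^{m-1}>1+mda$. In both cases the monomials satisfy a nontrivial relation.

Choose one of minimal total degree. If it were not smooth, its partial derivatives would be relations, hence zero. It would then
be the $p$-th power of a relation of smaller degree.
\end{proof}

\subsection{Passing to the limit}\label{limit}

We shall argue by contradiction, starting from a sequence of data $(q,\n,L,\phi,W)$ in which $p$ tends to infinity. Fix a
non-principal ultrafilter. In such an argument the letters $k$, $F$, $F_0$, $\Omega$, $\Theta$, $\partial$, $u$, $c$, etc.\ denote
ultraproducts, and the symbols $O(\cdot)$, $o(\cdot)$ are taken along the ultrafilter.

The fields now have characteristic zero. In particular $T$ is transcendental over $F_0=\ker\partial$ if $\partial T\neq0$. For any
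positive sequence $\Lambda$, the elements of $\Omega$ of height $O(\Lambda)$ form an algebraically closed field, and so do those of
height $o(\Lambda)$. We still write $\Omega(t)$ for the ordinary field of rational functions, so sections and Higgs fields have
finite degree. The formulas of Sections~\ref{configurations} and~\ref{higgs}, and Lemmas~\ref{basic} and~\ref{sections}, remain valid
by \L o\'s's theorem. If no member of the sequence is CM, then $\sigma$ preserves no line and no plane of $\g$.

\begin{defi}
A frame is a pair $(E,\TT)$, where $k\subset E\subset F$ is a field and $\TT$ is an $E$-vector space of $k$-derivations of $E$,
stable under brackets, such that $\partial_{|E}$ is an $F$-linear combination of elements of $\TT$.
\end{defi}

A frame extends to $E(x)$ for any $x\in F$. If $x$ is algebraic over $E$, take $E(x)\TT$. If $x$ is transcendental, let $\TT$
kill $x$, and take $E(x)\TT\oplus E(x)\,\partial/\partial x$.

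Frames will be obtained as follows. Let $x\in F^m$. Let $\mathcal A$ be a $k$-algebra of (classes of) sequences of polynomials in $m$
variables, possibly of unbounded degree, which contains the variables and is stable under partial derivatives. Let $E$ be the field
generated by the values $G(x)$, for $G\in\mathcal A$, and put
$$
\TT=\{X\in E^m\ :\ dG(x)\cdot X=0\ \text{ for all }G\in\mathcal A\text{ with }G(x)=0\}.
$$
Each $X\in\TT$ defines a derivation $G(x)\mapsto dG(x)\cdot X$ of $E$. Since Hessians are symmetric, the bracket of two of these is
again of this form. The vector $\partial x$ satisfies the linear equations defining $\TT$, so it lies in $F\TT$. Thus $(E,\TT)$ is a
frame, which we call {\em the frame of $(x,\mathcal A)$}.

\medskip

Fix a finite set $I\subset\Theta$ with at least $n$ elements, containing $\alpha$, $\beta$, $\alpha^q$ and $\beta^q$. From now on,
vectors such as $Xu$ or $Xv$ are indexed by $I$. Let $x$ be one of the configurations $u$, $v$, and suppose $X_ix=\Xi_i(x)$, for
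derivations $X_1,X_2$ and vector fields $\Xi_1,\Xi_2$. The chain rule gives
\begin{equation}\label{bracket}
[X_1,X_2]\,x=\big(X_1\Xi_2-X_2\Xi_1+[\Xi_1,\Xi_2]\big)(x),
\end{equation}
where the $X_i$ act on coefficients, in the coordinate $z$ or $w$ respectively.

\begin{lem}\label{horizontal}
Let $(E,\TT)$ be a frame such that $E$ contains the coordinates of the $v_\theta$, for $\theta\in I$. Let $\WW$ be the $F$-span of
the vectors $Xv$, for $X\in\TT$.
\begin{itemize}
\item[(a)] The space $\WW$ is defined over $F_0$.
\item[(b)] If $G\in F_0^I$ is orthogonal to $\WW$, there is a symmetric bilinear form $H$ on $\WW$, defined over $F_0$, such that
$H(Xv,X'v)=G\cdot XX'v$ for all $X,X'\in\TT$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\partial_{|E}=\sum f_lY_l$, with $Y_l\in\TT$ and the $f_l\in F$ linearly independent over $E$. From $\partial v=0$ we get $Y_lv=0$
for all $l$. Hence $\partial(Xv)=\sum f_l[Y_l,X]v$, and $\WW$ is stable under $\partial$. Its reduced echelon basis is then killed by
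$\partial$, which proves (a).

The expression $G\cdot XX'v$ is symmetric, because $G\cdot[X,X']v=0$. It is $E$-linear in $X$, and vanishes when $X'v=0$. So it defines
a form $H$. From $Y_lXX'v=[Y_l,X]X'v+X[Y_l,X']v$ we obtain
$$
\partial\big(H(y,y')\big)=H(\partial y,y')+H(y,\partial y')
$$
for $y=Xv$ and $y'=X'v$, hence for all $y,y'\in\WW$. So $H$ takes values in $F_0$ on $F_0$-rational vectors.
\end{proof}

\section{Comparison of heights}\label{comparison}

\begin{propo}\label{reverse}
For each $n\geq4$ there is a constant $B_n\geq1$ such that, if $p>B_n$ and $\deg\n\geq n$, then
$$
\h(c)\leq B_n\,(1+d^{1/(n-3)}a).
$$
\end{propo}

\begin{proof}
Put $\Lambda=1+d^{1/(n-3)}a$. If the statement is false, there is a sequence of data along which $p$ and $\h(c)/\Lambda$ tend to
infinity. We pass to the limit as in Section~\ref{limit}.

\medskip\noindent{\em Step 1: no nonzero Higgs field, for $u$ or for $v$, is nilpotent.} Suppose some section has excess at least $1$. Apply
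$\sigma$ to it repeatedly, until its degree goes up for the first time. By Lemma~\ref{sections}(a) we reach a section of excess at least
$0$ whose value at $T$ is $c$. Lemma~\ref{sections}(b) then gives $\h(c)=O(1+a)$, a contradiction. Our claim now follows from
Lemma~\ref{sections}(c). As the section $\infty$ has degree $0$, we also see that all the $u_\theta$ and $v_\theta$ are finite.

\medskip\noindent{\em Step 2: a frame of small dimension.} Let $(E,\TT)$ be the frame of the point $((u_\theta)_{\theta\in I},S)$ and of the
algebra of polynomials $G$ with $a\deg_uG+\h(S)\deg_SG=O(\Lambda)$. The field $E$ contains $T=S^{p^i}$, and $\TT$ kills $T$ if
$\partial T=0$. By Lemma~\ref{relations}(a), any $n-3$ of the $u_\theta$ satisfy with $S$ a smooth relation in that algebra. Its differential
is not a multiple of $dS$, since $\partial S\neq0$. So on the subspace of $\TT$ where $XS=0$, any $n-3$ of the linear forms $Xu_\theta$ are
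dependent. Therefore $\dim\TT\leq n-3$.

The elements of $E$ have height $O(\Lambda)$, so $c$ is transcendental over $E$. Extend the frame to $(\tilde E,\tilde\TT)$, with
$\tilde E=E(c)$. This field contains $b$, $\mu$ and the $v_\theta$ for $\theta\in I$. Let $\WW$ be the space attached to the extended frame by
Lemma~\ref{horizontal}. We have $\dim\tilde\TT\leq n-2$, and $\partial$ is a nonzero element of $F\tilde\TT$ which kills $v$. So
$\dim\WW\leq n-3$. The elements of $\WW$ vanish at $\alpha^q$ and $\beta^q$. Hence
$$
\WW'=\WW\oplus F\cdot1\oplus F\cdot v
$$
is a direct sum. It is a proper subspace of $F^I$, defined over $F_0$.

Put $y_\theta=v_\theta-b=\mu(\theta-T)/(u_\theta-c)$, and
$$
\Phi_\theta=\frac{y_\theta^2}{\theta-T},\qquad\Psi_\theta=\frac{y_\theta^3}{(\theta-T)^2}.
$$
The derivation $Z=\partial/\partial c$ of $\tilde\TT$ satisfies $Zy=(Z\mu/\mu)\,y+\Phi/\mu$. Therefore
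\begin{equation}\label{second}
Zv\equiv\Phi/\mu\pmod{1,v},\qquad Z^2v\equiv2\Psi/\mu^2\pmod{1,v,\Phi}.
\end{equation}
In particular $\Phi\in\WW'$.

\medskip\noindent{\em Step 3: the case $\partial T\neq0$.} Choose a nonzero $G\in F_0^I$ orthogonal to $\WW'$. Extend the form $H$ of
Lemma~\ref{horizontal} to a form on $F^I$, defined over $F_0$, whose kernel contains $1$ and $v$. By~(\ref{second}),
\begin{equation}\label{identities}
G\cdot\Phi=0,\qquad H(\Phi,\Phi)=2\,G\cdot\Psi .
\end{equation}
Now $U=\sum G_\theta(w-v_\theta)^2/(t-\theta)$ is a nonzero Higgs field for $v$, defined over $F_0$, and $U(T,b)=0$. By Step 1 and
Lemma~\ref{basic}(a), applied to $\sigma^{-1}U$, its discriminant has a simple pole at some $\theta$. In particular $G_\theta\neq0$.

Recall that $T$ is transcendental over $F_0$. Let $\mathrm{ord}$ be a valuation of $F_0(T,b)$, trivial on $F_0$, with
$\mathrm{ord}(T-\theta)=1$. As a polynomial in $w-v_\theta$, the expression $(T-\theta)U(T,w)$ reduces to $G_\theta(w-v_\theta)^2$, and its
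discriminant has order $1$. It is thus an Eisenstein polynomial, and $\mathrm{ord}(y_\theta)=1/2$. It follows that all components of $\Phi$
are integral. So are those of $\Psi$, except for $\Psi_\theta$, which has order $-1/2$. This contradicts the second identity
of~(\ref{identities}).

\medskip\noindent{\em Step 4: the case $\partial T=0$.} Here $\tilde\TT$ kills $T$, and $\partial b\neq0$ by~(\ref{nonzero}). Put
$\zeta=1/(t-T)$. The space $\WW'$ contains $\Phi$, $\partial\Phi$ and $\partial^2\Phi$. So it contains the values at $v$ of the vector
fields $\zeta$, $\zeta w$ and $\zeta w^2$.

Consider the vector fields $\Xi=\Xi_0+\Xi_1\zeta+\dots+\Xi_m\zeta^m$, with $\Xi_l\in\mathfrak{sl}_2(\tilde E)$ and $\Xi_0$ affine in $w$,
such that $\Xi(v)=Xv$ for some $X\in\tilde\TT$. We have just seen that for $m=1$ the top coefficient can be arbitrary.
By~(\ref{bracket}) and $[\mathfrak{sl}_2,\mathfrak{sl}_2]=\mathfrak{sl}_2$, the same holds for every $m\geq1$. By induction on $m$, the space
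$\WW'$ then contains the value at $v$ of every element of $\mathfrak{sl}_2(\tilde E)\,\zeta^m$. In particular it contains all the vectors
$((\theta-T)^{-m})_{\theta\in I}$. These span $F^I$, which is again a contradiction.
\end{proof}

Parts (a) and (b) of Theorem~\ref{main} follow from the next statement.

\begin{theo}\label{theoheight}
Assume $\deg\n\geq n\geq4$, $p>B_n$ and $d^{1/(n-3)}<q/(16B_n)$. Then
$$
a\leq16B_n/q,\qquad\h(c)\leq2B_n,\qquad\h(j)\leq20B_n\,q^2 .
$$
If these assumptions hold with $n=4$, then $\phi$ is CM.
\end{theo}

\begin{proof}
Put $\delta=d^{1/(n-3)}\geq1$. Lemma~\ref{easy} and Proposition~\ref{reverse} give
$$
qa\leq8B_n(1+\delta a)\leq8B_n+qa/2 .
$$
This is the first bound. It implies $\delta a<1$, whence the other two. If $n=4$ we get $a<1/d$. So $a=0$, and
Proposition~\ref{constant} applies.
\end{proof}

\section{Degree bounds for non-CM points on $X_0(\n)$}\label{degree}

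\begin{theo}\label{theodegree}
For each $n\geq4$ there is a constant $C_n$ such that, if $q=p>C_n$, $\deg\n\geq n$ and $d\leq p^{n-4}/C_n$, then $\phi$ is CM.
\end{theo}

\begin{proof}
Theorem~\ref{theoheight} covers $n\leq5$, so let $n\geq6$. If the statement is false, there is a sequence of non-CM data with $q=p$ tending
to infinity and $d=o(p^{n-4})$. We pass to the limit. By Theorem~\ref{theoheight}, $a=O(1/p)$ and $\h(c)=O(1)$.

Let $\Omega_0$ be the algebraically closed field of elements of height $o(1)$. It contains the coordinates of all the $u_\theta$, and the
$p$-th root of any element of height $O(1)$. It does not contain $T$. By the {\em rank} of a subset of $\g$ we mean the dimension of
its $\Omega(t)$-span.

Let $\s$ be the $\Omega(t)$-span of those Higgs fields for $u$ which are defined over $\Omega_0$ and kill $\partial u$; their poles need not
lie in $I$. By~(\ref{pairing}), each of them satisfies
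\begin{equation}\label{orthogonal}
\langle U(T),\xi\rangle=0,\qquad\text{where}\quad\xi=\frac{\partial b}\mu(z-c)^2-\partial T\,(z-c)\neq0 .
\end{equation}
As $T$ is transcendental over $\Omega_0$, it follows that $\dim\s\leq2$. We shall prove that $\s$ is a $\sigma$-stable plane,
contradicting Lemma~\ref{CM}.

\medskip\noindent{\em Step 1: no section has excess at least $3$, and no section with value $c$ at $T$ has excess at least~$2$.} If $\ell$ has
excess at least $3$, then $\ell$, $\sigma\ell$ and $\sigma^2\ell$ have excess at least $1$. By Lemma~\ref{sections}(b) and (c), their lines
lie in $\s$. These lines are distinct, since $\sigma$ preserves no line or plane. But three distinct nilpotent lines span $\g$, a
contradiction. For the second assertion, apply the first to $\sigma^{-1}\ell$ and use Lemma~\ref{sections}(a).

\medskip\noindent{\em Step 2: the conormal space has rank $2$.} Let $(E,\TT)$ be the frame of the coordinates of $(u_\theta)_{\theta\in I}$ and of
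the algebra of polynomials of degree $o(p)$. Then $E\subset\Omega_0$. As $da=o(p^{n-5})$, Lemma~\ref{relations}(b) gives a smooth relation of
degree $o(p)$ between any $n-4$ coordinates. So $\dim\TT\leq n-5$. Let $\NN$ be the $E$-space of Higgs fields for $u$, defined over $E$ and with
poles in $I$, which kill $\TT u$. Then
$$
\dim_E\NN\geq|I|-2-(n-5)\geq3,\qquad\NN\subset\s .
$$

Suppose $\NN$ has rank $1$. It then contains elements $U\neq0$ and $\nu U$, with $\nu\in E(t)$ nonconstant. By Step 1 and
Lemma~\ref{sections}(c), $U$ is not nilpotent. Choose $t_1\in k\setminus I$ such that $U(t_1)$ is not nilpotent, and such that
$U'=(\nu-\nu(t_1))U$ has a simple zero at $t_1$. Let $\xi_1,\xi_2$ be a basis of $U(t_1)^\perp$ in $\mathfrak{sl}_2(E)$. By the residue
formula~(\ref{residue}), $\NN$ kills the value at $u$ of $\xi_i/(t-t_1)$. So there are $X_i\in\TT$, and affine fields $\ell_i$ over $E$, such
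that $X_iu$ is the value of $\ell_i+\xi_i/(t-t_1)$. By~(\ref{bracket}) and~(\ref{residue}),
$$
0=U'\cdot[X_1,X_2]u=-\frac{d\nu}{dt}(t_1)\,\langle U(t_1),[\xi_1,\xi_2]\rangle .
$$
This is absurd, as $[\xi_1,\xi_2]$ is a nonzero multiple of $U(t_1)$. So $\NN$ has rank $2$, and spans $\s$.

Take $U_1,U_2\in\NN$ independent over $\Omega(t)$. By~(\ref{orthogonal}), $\xi$ is proportional to $[U_1,U_2](T)$. Hence its root $c$ is
algebraic over $E(T)$. If $\partial T$ were zero, $c$ would be a double root, so it would lie in $E(T)$, and~(\ref{orthogonal}) would read
$U(T,c)=0$. Every $U\in\NN$ would then have square discriminant, and be nilpotent by Lemma~\ref{basic}(a). This is impossible for a linear
space of rank $2$. So $\partial T\neq0$.

Extend the frame to $E(T)$, then to $\tilde E=E(T,c)$, and call the result $(\tilde E,\tilde\TT)$. The elements of $\tilde E$ have height $O(1)$.

\medskip\noindent{\em Step 3: the space $\NN'=\{U\in\tilde E\NN:U(T)\in\tilde E\cdot(z-c)^2\}$ has rank $2$.} As $\partial T\neq0$,
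relation~(\ref{orthogonal}) shows that $\NN'$ is defined by the single condition $U(T,c)=0$. If it has rank $1$, it is therefore a hyperplane.
Now $\Omega\NN$ has at most one hyperplane of rank $1$: two of them would meet nontrivially, so their sum would have rank $1$. Thus
$\Omega\NN'$ is stable under $\mathrm{Aut}(\Omega/E)$, hence defined over $E$.

A nonzero $U\in\NN\cap\NN'$ has a discriminant which vanishes at the transcendental $T$. So it is nilpotent, and its section has value $c$
at $T$. Since $\dim\NN'\geq2$, this section has excess at least $2$, contrary to Step 1.

Therefore $\NN'$ spans $\s$. By Lemma~\ref{basic}(b), its elements are Higgs fields for $v$ which kill $\tilde\TT v$.

\medskip\noindent{\em Step 4: $b$ is algebraic over $F_0(T)$.} Consider the Higgs fields for $v$ which have poles in $I$ and kill $\tilde\TT v$.
By Lemma~\ref{horizontal}(a) they form a space defined over $F_0$, and by Step 3 it has rank at least $2$. Take $U_1'$, $U_2'$ in it, with
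coefficients in $F_0$ in the coordinate $w$, and independent over $\Omega(t)$. Apply~(\ref{pairing}) to the derivation
$\partial/\partial T$ of $\tilde\TT$, which kills $u$. We find that $U_1'(T)$ and $U_2'(T)$ are orthogonal to a nonzero field $\eta$ which
vanishes at $b$. So the nonzero polynomial $[U_1',U_2'](T)\in F_0(T)[w]$ vanishes at $b$.

Let $\Gamma\in F_0[t,w]$ be irreducible with $\Gamma(T,b)=0$. Its derivative in $w$ does not vanish at $(T,b)$.

\medskip\noindent{\em Step 5: $\sigma^{-1}\NN'\subset\s$.} In the formula
$$
u_\theta=\frac{s_\theta-s_\alpha}{s_\beta-s_\alpha},\qquad s_\theta=\frac{\theta-T}{v_\theta-b},
$$
replace $(T,b)$ by $(t,w)$. This turns the coordinates of $u$ into rational functions $u(t,w)$ over $F_0$, of bounded degree and regular at
$(T,b)$. Let $G$ be any relation of degree $o(p)$ between the coordinates of $(u_\theta)_{\theta\in I}$. The numerator of $G(u(t,w))$ has
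degree $o(p)$, and vanishes at $(T,b)$. Its resultant with $\Gamma$, with respect to $w$, is a polynomial in $t$ over $F_0$, of degree $o(p)$,
which vanishes at $T$. For almost every member of our sequence, $T$ has degree $p$ over $F_0=F^p$. So the resultant is zero, and $\Gamma$ divides
$G(u(t,w))$ in the local ring of $F_0[t,w]$ at $(T,b)$.

Let $\partial_0$ be the derivation $x^p\mapsto(\partial x)^p$ of $F_0$. Extend it to a derivation from that local ring to~$F$, sending $t$ to $0$ and
choosing the image of $w$ so that $\Gamma$ is killed. It then kills each $G(u(t,w))$. We have thus produced a variation with
$\dot v=\partial_0v$, such that $dG(u)\cdot\dot u=0$ for all $G$ as above. In other words $\dot u\in F\TT u$. For $U\in\NN'$,
Lemma~\ref{basic}(b) gives
$$
0=U\cdot\dot u=U\cdot\partial_0v=\big((\sigma^{-1}U)\cdot\partial u\big)^p .
$$
The coefficients of the Higgs field $\sigma^{-1}U$ are $p$-th roots of elements of $\tilde E$, so they lie in $\Omega_0$. Hence
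$\sigma^{-1}U\in\s$.

\medskip

By Steps 3 and 5, $\s$ is a plane stable under $\sigma$. This contradiction proves the theorem.
\end{proof}

After enlarging the constants, this completes the proof of Theorem~\ref{main}.

\begin{coro}\label{quadratic}
There is an absolute constant $p_0$ with the following property. Let $q$ be a power of a prime $p>p_0$, and let $\n\in\F_q[T]$ be
squarefree, of degree at least $4$. Then every point of degree at most $2$ of $X_0(\n)$ over $\F_q(T)$, and every $\F_q(T)$-rational point of
$X_0^+(\n)$, is a cusp or a CM point.
\end{coro}

\begin{proof}
A rational point of $X_0^+(\n)$ lifts to a point of degree at most $2$ of $X_0(\n)$. A point of $Y_0(\n)(L)$ with $j\neq0$ is represented by a
pair $(\phi,W)$ over $L$, since the automorphisms of $\phi$ preserve every submodule. Now apply Theorem~\ref{main}(b), with $p_0=2C_4$.
\end{proof}

\begin{rema}
{\rm With $n=\deg\n$, Theorem~\ref{theodegree} says that a cyclic $\n$-isogeny of a non-CM module, over an extension of degree $d$ of
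$\F_p(T)$, has degree less than $C_n\,p^4\,d$ as soon as $p>C_n$. The examples of the introduction show that $p^4$ cannot be replaced by
anything of smaller order than $p^3$. The factor $p$ is lost in Steps 2 and 3, where we use $\dim\NN\geq3$; the hypothesis $d=o(p^{n-3})$
would only give $\dim\NN\geq2$.}
\end{rema}

\end{document}
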